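\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SF}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Entire Ginzburg--Landau solutions in $\R^3$:\\
Energy quantization and $N$-junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an arbitrary entire solution $u:\R^3\to\C$ of the Ginzburg--Landau equation. We prove that its energy in the ball of radius $r$, divided by $\pi r\log r$, converges to an even integer or to $+\infty$, and that every nonnegative even integer occurs. In the finite case each blow-down is a union of half lines whose multiplicities are the squares of their degrees. The proof rests on a sharp bound for the energy of most spheres, which improves the classical monotonicity formula by a logarithm.
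\end{abstract}

\section{Introduction}

We study entire solutions $u:\R^n\to\C$ of
\begin{equation}\label{GL}
\Delta u+(1-|u|^2)u=0,
\end{equation}
the Euler--Lagrange equation of
\[
E(u,\Omega)=\int_\Omega e\,dx,\qquad e=\frac{|\nabla u|^2}{2}+W,\qquad W=\frac{(1-|u|^2)^2}{4}.
\]
These solutions model the cores of vortices in superfluids and superconductors. They all satisfy $|u|\le1$, see \cite{Fa,PS}.

For $n=2$ the energy is quantized. Brezis, Merle and Rivi\`ere \cite{BMR} proved that $\int(1-|u|^2)^2$ is either infinite or equal to $2\pi d^2$, where $d$ is the degree at infinity. In the second case $E(u,B_r)\sim\pi d^2\log r$. It was recently shown that the integral is finite whenever $|u|\to1$ at infinity \cite{CWYY,LY}.

For $n=3$ vortices are filaments and the natural growth of the energy is $r\log r$. After rescaling, the energy of a family of solutions with this growth concentrates on a stationary rectifiable varifold \cite{LR2,BBO}. For minimizers its multiplicity is an integer \cite{LR1}. Pigati and Stern \cite{PS} proved that for general solutions the multiplicity lies in $\{1\}\cup[2,\infty)$, and that all these values occur. Thus quantization fails for families.

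The examples in \cite{PS} come from the helical solutions of \cite{DDMR}, and each member of the family is a rescaling of a different entire solution. They leave open the three dimensional form of the problem solved in \cite{BMR}: is the energy of a \emph{single} entire solution quantized? Set
\[
\cN(r)=\frac{E(u,B_r)}{\pi r\log r}.
\]
A straight vortex of degree one has $\cN(r)\to2$. A solution with $\limsup\cN(r)<2$ is constant; this is due to Sandier and Shafrir \cite{SS} for minimizers (with $\liminf$) and to Pigati and Stern \cite{PS} in general. To our knowledge neither the existence of the limit of $\cN(r)$ nor the discreteness of its values was known. We settle both points, with no assumption of minimality, stability, symmetry or growth.

For $b\in\SF^2$ let $\ell(b)=\{tb:t\ge0\}$.

\begin{theorem}\label{T1}
Let $u:\R^3\to\C$ be a solution of \eqref{GL}. Then $N(u)=\lim_{r\to\infty}\cN(r)$ exists and
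\[
N(u)\in\{0,2,4,6,\dots\}\cup\{+\infty\}.
\]
If $N(u)$ is finite, every sequence $r_k\to\infty$ has a subsequence such that
\begin{equation}\label{bd}
\frac{r_k^2\,e(r_kx)}{\pi\log r_k}\,dx\rightharpoonup\sum_{i=1}^p d_i^2\,\cH^1|_{\ell(b_i)}.
\end{equation}
Here $b_1,\dots,b_p\in\SF^2$ are distinct, $d_i\neq0$ is the degree of $u(r_k\cdot)$ around $\ell(b_i)$, and
\begin{equation}\label{rel}
\sum_i d_i=0,\qquad\sum_i d_i^2b_i=0,\qquad\sum_i d_i^2=N(u).
\end{equation}
\end{theorem}

We call the configuration $(b,d)$ in \eqref{bd} a \emph{blow-down} of $u$. The list of values is exact: $u\equiv0$ has $N(u)=+\infty$, $u\equiv1$ has $N(u)=0$, and the other values are attained by junctions.

\begin{theorem}\label{T2}
For each $m\ge1$ there is a solution $U:\R^3\to\C$ of \eqref{GL} with $N(U)=2m$ whose zero set consists of $m$ coplanar lines that meet at the origin at equal angles.
\end{theorem}

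The classical monotonicity formula says that $E(u,B_r)/r$ is nondecreasing. Both theorems depend on the fact that, up to a small error, one can also divide by $\log r$.

\begin{theorem}\label{T3}
Given $A>0$ and $\epsilon>0$ there is $r_0$ with the following property. If $u$ solves \eqref{GL} in $B_R\subset\R^3$ and $|u|\le1$, then
\[
\cN(R)\le A\quad\Rightarrow\quad\cN(r)\le A+\epsilon,\qquad r_0\le r\le R.
\]
\end{theorem}

Our last result identifies the blow-downs at the first level above the straight vortex. Let
\[
H(b)=-\sum_{i\ne l}d_id_l\log|b_i-b_l|
\]
be the energy of point vortices on $\SF^2$, and let $\nabla_iH$ be its spherical gradient in $b_i$.

\begin{theorem}\label{T4}
Assume that $0<N(u)<\infty$ and that all blow-downs of $u$ have the same number of half lines, as is always the case when $N(u)\le6$. Then every blow-down is a critical point of $H$. If $N(u)=4$, every blow-down is a pair of orthogonal lines.
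\end{theorem}

We do not prove that the blow-down is unique, and we make no claim for $n\ge4$.

The proof resembles in outline, and takes the language of fibers from, Fusco's construction of planar $N$-junctions for the vector Allen--Cahn equation \cite{Fu}. He decomposes a disc into circles, called fibers, and estimates sharply the energy of each fiber. The energy left over bounds the radial derivative and the measure of the exceptional fibers. A pointwise estimate then allows him to follow the angular position of the interfaces from one fiber to the next.

Our fibers are the spheres $S_r=\partial B_r$. Since $u$ is not a minimizer, we compare each fiber with its neighbours instead of a test map. Let $Q(r)$ be the integral over $S_r$ of $2W$ plus the square of the radial derivative. This is essentially the derivative of $E(u,B_r)/r$ with respect to $\log r$. The central estimate, Proposition \ref{fiber}, is that outside a small set of radii
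\begin{equation}\label{idea}
\int_{S_\rho}e\le\int_1^{o(\rho)}Q(\rho+h)\frac{dh}{h}+o(\log\rho).
\end{equation}
To prove it we show that almost all the energy of the fiber lies in annuli around clusters of vortices. Over each annulus we place a narrow cone, and a virial identity bounds the energy of the annulus by the contribution of that cone to the right hand side. Averaging \eqref{idea} in $\rho$ shows that $\cN$ is asymptotically nondecreasing. Where $\cN$ is asymptotically constant equality holds, and this forces the multiplicities to be $d_i^2$.

Several tools are taken from earlier work. The covering argument and the Hodge decomposition in Section \ref{Spt} follow \cite{LR2,BBO}. Typical slices of a vortex set were studied in \cite{LR2} and in \cite{PS}, where the multiplicity is expressed through the degrees and mutual distances of the vortices in a slice. The second moment argument in Section \ref{Sgeo} is modelled on the analysis of the planar heat flow by Bethuel, Orlandi and Smets \cite{BOS1,BOS2}, with $\log r$ in the role of time. In Theorem \ref{T2} the case $m=1$ is classical. We also recall, without having been able to check the reference, a construction by Caselli and Picenni of a solution vanishing on two orthogonal lines, and we claim no novelty for $m=2$.

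Section \ref{Sbas} collects identities and local estimates. Section \ref{Spt} describes a solution away from its vortices. Section \ref{Sfib} contains the proof of \eqref{idea}. The four theorems are proved in Section \ref{Sgeo}.

\section{Basic identities and lemmas}\label{Sbas}

From now on $u$ solves \eqref{GL} in $B_R\subset\R^3$ and $|u|\le1$. We identify $\C$ with $\R^2$. The stress tensor $T=eI-(\partial_iu\cdot\partial_lu)_{il}$ satisfies $\dv T=0$ and $|T|\le Ce$. Set $\nu=x/|x|$, $q=2W+|\partial_\nu u|^2$ and
\[
\Theta(r)=\frac{E(u,B_r)}{r},\qquad J(r)=\int_{S_r}\big(e-|\partial_\nu u|^2\big),\qquad Q(r)=\int_{S_r}q.
\]
From $\dv(Tx)=e+2W$ and $\dv(T\nu)=q/|x|$ we get
\begin{equation}\label{mono}
J=\Theta+\frac2r\int_{B_r}W,\qquad r\Theta'=\int_{S_r}|\partial_\nu u|^2+\frac2r\int_{B_r}W,\qquad rJ'=Q.
\end{equation}
The same identities hold about any center. They imply
\begin{equation}\label{JT}
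\Theta\le J\le3\Theta,\qquad\frac1r\int_{B_r}W\le\Theta(2r)-\Theta(r),\qquad J(r)\le\int_{S_r}e\le J(r)+Q(r).
\end{equation}

\begin{lemma}\label{grad}
Let $s=1-|u|^2$. Then $|\nabla u|^2+|\nabla s|\le Cs$ in $B_{R-5}$, with $C$ universal.
\end{lemma}
\begin{proof}
We have $-\Delta s+2|u|^2s=2|\nabla u|^2$ and $s\ge0$. The Green function of $-\Delta+2$ in $B_2(x)$ gives $s(x)\ge c\int_{B_1(x)}|\nabla u|^2$. This integral controls $|\nabla u(x)|^2$, because $\nabla u$ solves a linear system with bounded coefficients. Hence $|\Delta s|\le Cs$, and the Harnack inequality and the gradient estimate give $|\nabla s|\le Cs$.
\end{proof}

By Meyers' estimate \cite{Me} we can fix $s_0\in(0,\frac12)$ so that every solution of $\dv(a\nabla\phi)=0$ in $B_h$, with $1-s_0\le a\le1$, satisfies
\begin{equation}\label{Mey}
\|\nabla\phi\|_{L^{24}(B_{h/2})}\le Ch^{\frac18-\frac32}\|\nabla\phi\|_{L^2(B_h)}.
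\end{equation}
The \emph{vortex set} is $Z=\{s\ge s_0\}$. We use the $\eta$-ellipticity theorem of \cite{LR2,BBO} in the following form; see also the introduction of \cite{PS}.

\begin{lemma}\label{eta}
There are $\eta_0>0$ and $\bar r>1$ such that
\[
x\in Z,\quad r\ge\bar r,\quad B_r(x)\subset B_R\quad\Rightarrow\quad E(u,B_r(x))\ge\eta_0\,r\log r.
\]
\end{lemma}

The field $u\times\nabla u=u_1\nabla u_2-u_2\nabla u_1$ is divergence free. Fix a smooth function $\kappa$ on $[0,1]$ with $\kappa(s)=1/(1-s)$ for $s\le s_0$, and define
\[
j=\kappa(s)\,u\times\nabla u,\qquad w=j-u\times\nabla u,\qquad\omega=\curl j,\qquad T^0(j)=\tfrac12|j|^2I-j\otimes j.
\]
Outside $Z$ the field $j$ is the gradient of the local phase of $u$. Lemma \ref{grad} and interior regularity give, in $B_{R-5}$,
\begin{equation}\label{pt}
\begin{split}
&|w|\le Cs|\nabla u|\le C\min\{e,s^{3/2}\},\qquad|\nabla w|\le C,\qquad|\omega|\le C\mathbf 1_Z\le CW,\\
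&|T-T^0(j)|+\big|e-\tfrac12|j|^2\big|\le Cs^2.
\end{split}
\end{equation}

\section{A pointwise estimate away from the vortex set}\label{Spt}

We now consider a sequence of solutions that satisfies
\begin{description}
\item[H] $u=u_k$ solves \eqref{GL} in $B_R$, where $R=R_k\to\infty$. Moreover $|u|\le1$ and $E(u,B_R)\le\pi ARL$, where $L=\log R$ and $A$ is fixed.
\end{description}
We usually omit $k$, and statements are meant for large $k$. Constants may depend on $A$ but not on $k$. By \eqref{mono},
\begin{equation}\label{up}
E(u,B_h(x)\cap B_{R/2})\le ChL\qquad\text{for all }x\text{ and }h.
\end{equation}
Let $\chi$ be a cutoff supported in $B_{R/4}$, equal to $1$ on $B_{R/8}$, with $|\nabla\chi|\le C/R$. Set
\[
\cB\omega(x)=\frac1{4\pi}\int\frac{\omega(y)\times(x-y)}{|x-y|^3}\,dy,\qquad v=j-\cB(\chi\omega).
\]

\begin{lemma}\label{far}
Fix $\delta\in(0,\frac12)$.
\begin{enumerate}
\item[(i)] For all $x$ and all $h\ge R^\delta$,
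\[
\int_{B_h(x)}|\chi\omega|\le C_\delta h,\qquad\int_{|y-x|\ge h}\frac{|\chi\omega|(y)}{|x-y|^2}\,dy\le\frac{C_\delta}{h}.
\]
\item[(ii)] $\int_{B_r}|v|^2\le Cr+C\int_{B_{2r}}W$ for $R^\delta\le r\le R^{1-\delta}$.
\item[(iii)] If $|x|\le R^{1-\delta}$, $R^\delta\le h\le R^{1-\delta}$ and $B_h(x)\cap Z=\emptyset$, then, uniformly,
\[
s(x)+|v(x)|=o(1/h),\qquad e(x)\le C_\delta/h^2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $y\in Z\cap B_{R/4}\cap B_h(x)$. By \eqref{mono} centered at $y$ and \eqref{up}, there is $\sigma\in[R^{\delta/4},R^{\delta/2}]$ with $\int_{B_{5\sigma}(y)}W\le C_\delta\sigma$. By Lemma \ref{eta}, $\sigma\le C_\delta E(u,B_\sigma(y))/L$. Vitali's covering lemma and \eqref{up} give $|Z\cap B_{R/4}\cap B_h(x)|\le C_\delta h$. With \eqref{pt} this proves the first inequality in (i). The second follows by summing over dyadic shells.

2. The Helmholtz decomposition of $\chi j$ reads
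\[
v=\nabla\Delta^{-1}\dv(\chi w)+\cB(\nabla\chi\times j)+\nabla\Delta^{-1}\big(\nabla\chi\cdot(u\times\nabla u)\big).
\]
In $B_{R/16}$ the last two terms are bounded by $CR^{-3}\int_{B_R}|\nabla u|\le CL^{1/2}/R$. The first is a Calder\'on--Zygmund integral. By $|w|\le Ce$ and \eqref{up}, the points at distance at least $h$ from $x$ contribute at most $CL/h^2$ to its value at $x$. Splitting $w$ along $S_{2r}$ and using the $L^2$ bound and $|w|^2\le CW$, we obtain (ii).

3. In the situation of (iii) write $u=\varrho\exp(i\phi)$ in $B_h(x)$. Then $\dv(\varrho^2\nabla\phi)=0$, so $\|\nabla\phi\|_{L^{24}(B_{h/2}(x))}^2\le Ch^{-7/4}L$ by \eqref{Mey} and \eqref{up}. Since $\varrho(1+\varrho)\ge1$, the equation for $\varrho$ gives $(-\Delta+1)(1-\varrho)\le|\nabla\phi|^2$. The fundamental solution of $-\Delta+1$ lies in $L^{12/11}$, and boundary values have an exponentially small effect in the interior. Hence $s\le h^{-3/2}$ and $|w|\le Ch^{-9/4}$ in $B_{h/4}(x)$.

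Using $|\nabla w|\le C$ within distance $h^{-3}$ of $x$, we see that $B_{h/4}(x)$ contributes at most $Ch^{-9/4}\log h$ to the singular integral. With Step 2 this gives $|v(x)|=o(1/h)$. The bound for $e$ follows from (i) and \eqref{pt}.
\end{proof}

A \emph{window} is a sequence $(x_k,h_k)$ with $|x_k|\le R^{1-\delta}$ and $R^\delta\le h_k\le R^{1-\delta}$ for some $\delta>0$.

\begin{lemma}\label{lim}
Every window has a subsequence along which
\[
\frac{h_k^2\,e(x_k+h_kx)}{\pi L}\,dx\rightharpoonup\mu,\qquad\frac{Z-x_k}{h_k}\to S=\operatorname{supp}\mu
\]
(the sets converge locally in the Hausdorff sense), and
\[
h_k\,j(x_k+h_k\cdot)\to j_\infty,\qquad h_k^2\,T(x_k+h_k\cdot)\to T^0(j_\infty)
\]
locally uniformly outside $S$. Moreover:
\begin{enumerate}
\item[(i)] If $b_k\to b$ in $\SF^2$ and $\int_{B_{Mh_k}(x_k)}|\partial_{b_k}u|^2=o(h_kL)$ for every $M$, then $S+\R b=S$.
\item[(ii)] If $S$ is contained in a line, then $j_\infty=d\nabla\theta$, where $\theta$ is the angle and $d$ is the degree around the line.
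\item[(iii)] If $x_k=0$ and $J(Mh_k)-J(h_k/M)=o(L)$ for every $M$, then $\mu$ is a finite sum $\sum m_i\cH^1|_{\ell(b_i)}$ with $m_i>0$. The degrees $d_i$ around these half lines satisfy $\sum d_i=0$, and
\begin{equation}\label{jinf}
j_\infty(r\xi)=\frac1r\,\xi\times\nabla_{\SF^2}\Psi(\xi),\qquad\Psi(\xi)=\sum_id_i\log|\xi-b_i|.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
1. Choose a subsequence along which the measures and the sets converge. By \eqref{up} and Lemma \ref{eta},
\begin{equation}\label{ahl}
cr\le\mu(B_r(y))\le Cr,\qquad y\in S,\ r>0.
\end{equation}
By Lemma \ref{far} (iii), $\mu=0$ outside $S$. By Lemma \ref{far} (i) we can assume that $h_k^2\omega(x_k+h_k\cdot)$ converges to a divergence free measure $\omega_\infty$ supported in $S$, and the tails of the Biot--Savart integrals are uniformly small. The convergence of $j$ and $T$, with $j_\infty=\cB\omega_\infty$, follows from Lemma \ref{far} (iii) and \eqref{pt}.

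2. Where $S$ is contained in a segment, $\omega_\infty$ is a constant multiple of the unit tangent times $\cH^1$. Indeed, test functions that vanish on the segment show that $\omega_\infty$ is tangent, and general ones show that it is constant. By Stokes' theorem the constant is $2\pi$ times the degree. This gives (ii).

3. In case (i) the equation $\dv(Tb_k)=0$ and the Cauchy--Schwarz inequality give $\partial_b\mu=0$.

4. In case (iii) test $\dv T=0$ with $X=\varphi(|x|/h_k)\zeta(\nu)\nu$, where $\varphi\in C^1_c(0,\infty)$ and $\zeta\in C^1(\SF^2)$. We have $h_kT:\nabla X=\varphi'\zeta e+O(q+\sqrt{qe})$. By \eqref{mono} the integral of $q$ over the support of $X$ is $o(h_kL)$. Hence $\int\varphi'\zeta\,d\mu=0$, that is, $\mu=dr\otimes\lambda$ in polar coordinates. By \eqref{ahl} each point in the support of $\lambda$ is an atom of mass at least $c/2$, so the support is finite. Step 2 and $\dv\omega_\infty=0$ give $\sum d_i=0$, and \eqref{jinf} is the sum of the Biot--Savart fields of the half lines.
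\end{proof}

\section{A sharp bound for the energy of a fiber}\label{Sfib}

Let $\Lambda\ge1$. We say that a radius $\rho$ is \emph{$\Lambda$-regular} if
\begin{equation}\label{reg}
\int_{S_\rho}|v|^2\le\Lambda\qquad\text{and}\qquad\int_{\rho-h}^{\rho+h}Q\le\Lambda h\quad\text{for }0<h\le\rho/2.
\end{equation}

\begin{lemma}\label{bad}
Fix $\delta\in(0,\frac12)$ and let $\Sigma$ be the set of radii in $[R^\delta,R^{1-\delta}]$ that are not $\Lambda$-regular. Then $\int_\Sigma d\rho/\rho\le CL/\Lambda$.
\end{lemma}
\begin{proof}
The maximal inequality, Lemma \ref{far} (ii) and \eqref{JT} give
\[
\frac{|\Sigma\cap[r,2r]|}{r}\le\frac C\Lambda\big(1+J(3r)-J(r/2)+\Theta(8r)-\Theta(4r)\big).
\]
Now sum over the $O(L)$ dyadic values of $r$.
\end{proof}

\begin{proposition}\label{fiber}
Assume $\mathbf H$. Fix $\delta\in(0,\frac12)$, $\Lambda\ge1$ and a continuous $\zeta:\SF^2\to[0,1]$. Then, uniformly for $\Lambda$-regular $\rho\in[R^\delta,R^{1-\delta}]$,
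\begin{equation}\label{fib}
\int_{S_\rho}\zeta(\nu)\,e\le\int_{1<|x|-\rho<\rho/L}\frac{\zeta(\nu)\,q}{|x|-\rho}\,dx+o(L).
\end{equation}
\end{proposition}
\begin{proof}
Take a sequence of regular radii with $\log\rho/L\to\tau$. It suffices to find, for each $\epsilon>0$, a subsequence along which \eqref{fib} holds with error $\epsilon L$. In this proof constants may depend on $\Lambda$. By \eqref{reg}, the integral on the right is at most $CL$, even for $\zeta=1$. Set
\[
z(x)=\big||x|-\rho\big|,\qquad\hat x=\rho x/|x|,\qquad h_0=R^\alpha,
\]
where $\alpha\in(0,\delta)$ will be chosen small.

\smallskip
1. \emph{The vortex set near the fiber.} By \eqref{JT} and \eqref{reg} the shell $\{z\le2h_0\}$ has energy at most $Ch_0L$. By Lemma \ref{eta}, a maximal $2h_0$-separated subset of $Z\cap\{z\le h_0\}$ has at most $C_\alpha$ points. Let $a_1,\dots,a_m$ be their projections on $S_\rho$. We can assume that $m$ does not depend on $k$. Set $D(x)=\min_i|x-a_i|$, with $D=\infty$ if $m=0$. We claim that there are $\epsilon_k\to0$ such that
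\begin{equation}\label{thin}
y\in Z,\quad z(y)\le\rho/\log L\quad\Rightarrow\quad D(\hat y)\le4h_0+4\epsilon_kz(y).
\end{equation}

If $z(y)\le h_0$, then $D(\hat y)\le4h_0$ by maximality. Next take any sequence $y\in Z$ with $h=z(y)\in[h_0,\rho/\log L]$, and let $b=y/|y|$. In $B_{Mh}(y)$ we have $\nu=b+o(1)$ and $\int|\partial_\nu u|^2\le\Lambda(M+1)h$. So Lemma \ref{lim} (i) applies to the window $(y,h)$, and $Z$ contains a point at distance $o(h)$ from $\hat y=y\pm hb$.

Since the sequence was arbitrary, there are $\epsilon_k\to0$ such that every such $y$ has a successor $y'\in Z$ with $|y'-\hat y|\le\epsilon_kz(y)$. Then $z(y')\le\epsilon_kz(y)$, and the projections of $y$ and $y'$ are at most $2\epsilon_kz(y)$ apart. Iterating until $z\le h_0$ proves \eqref{thin}.

Let $x\in S_\rho$ with $D(x)\ge8h_0$. For $y\in Z$ we have $z(y)\le|x-y|$ and $|x-\hat y|\le2|x-y|$. So \eqref{thin} gives $\operatorname{dist}(x,Z)\ge\min\{D(x)/6,\rho/\log L\}$, and Lemma \ref{far} (iii) yields
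\begin{equation}\label{eD}
e(x)\le C_\alpha\big(D(x)^{-2}+\rho^{-2}\log^2L\big).
\end{equation}

2. \emph{The cores.} We show that
\begin{equation}\label{core}
\int_{S_\rho\cap\{D\le8h_0\}}e\le C\alpha L+C_\alpha,
\end{equation}
with $C$ independent of $\alpha$. By Lemma \ref{grad} the values of $W$ on a unit ball are comparable. Hence \eqref{pt} and Lemma \ref{far} (i) give, for $x\in S_\rho$,
\[
|\cB(\chi\omega)(x)|\le\frac{C_\alpha}{h_0}+CG(x),\qquad G(x)=\int_{z(y)\le h_0}\frac{W(y)}{1+|x-y|^2}\,dy.
\]
Set $t(y)=1+z(y)$. For $p>1$ the norm of $(1+|\cdot-y|^2)^{-1}$ in $L^p(S_\rho)$ is at most $C_p\,t(y)^{2/p-2}$. H\"older's inequality with exponents $\frac43$ and $4$ and the bound $\int_{z\le h}W\le\Lambda h$ give
\[
\int_{S_\rho}G^2\le C\iint_{z(y)\le z(y')\le h_0}\frac{W(y)\,W(y')}{t(y)^{1/2}\,t(y')^{3/2}}\le C\int_{z(y')\le h_0}\frac{W(y')}{t(y')}\le C\log h_0.
\]
The set in \eqref{core} has area at most $C_\alpha h_0^2$, and $\int_{S_\rho}(|v|^2+W)\le2\Lambda$ by \eqref{reg}. Since $e\le C(|j|^2+W)$, we obtain \eqref{core}.

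\smallskip
3. \emph{The annuli.} Along a subsequence the limits
\[
\alpha_{il}=\lim\frac{\log(h_0+|a_i-a_l|)}{L}\in[\alpha,\tau]
\]
exist. Let $\alpha=\beta_0<\dots<\beta_P=\tau$ be the list of the numbers $\alpha$, $\tau$ and $\alpha_{il}$. Let $\eta>0$ be less than a quarter of the smallest gap in this list. For $0\le p<P$ the condition $\alpha_{il}\le\beta_p$ is an equivalence relation. Choose one point $a$ in each class and consider the shell
\[
\mathcal A=\{h_-\le|x-a|\le h_+\},\qquad h_-=R^{\beta_p+\eta},\quad h_+=R^{\beta_{p+1}-\eta}.
\]
The points in the class of $a$ are at distance $o(h_-)$ from $a$, and the others are much farther than $h_+$. So $D(x)=(1+o(1))|x-a|$ in $\mathcal A$, and the shells obtained from all $p$ and all classes are disjoint. There are at most $C_\alpha$ of them.

Suppose $m\ge1$. A point of $S_\rho$ with $D\ge8h_0$ that lies in no shell has $R^{\beta_p-2\eta}\le D\le R^{\beta_p+2\eta}$ for some $p\le P$. By \eqref{eD},
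\begin{equation}\label{rest}
\int_{(S_\rho\cap\{D\ge8h_0\})\setminus\bigcup\mathcal A}e\le C_\alpha\eta L+o(L).
\end{equation}
For $m=0$ this is immediate from \eqref{eD}.

Fix one shell. Use coordinates $(x',x_3)$ with origin at $a$ and third axis in the direction of $a$; $|x|$ still denotes the distance from the center of $S_\rho$. By \eqref{thin}, in every window $(a,h)$ with $h_-\le h\le h_+$ the set $S$ is contained in the third axis. So the circles $\{|x'|=h,\ x_3=0\}$ avoid $Z$, and $u$ has the same degree $d$ on all of them. It is bounded by Lemma \ref{far} (iii), and we can assume that it does not depend on $k$. Fix $\gamma\in(0,\frac12)$. By Lemma \ref{lim} (ii),
\begin{equation}\label{model}
T=T^0(d\nabla\theta)+o(|x-a|^{-2}),\qquad e=\frac{d^2}{2|x'|^2}+o(|x-a|^{-2}),
\end{equation}
uniformly in $\mathcal A\cap\{|x'|\ge\gamma|x-a|/2\}$. In particular
\begin{equation}\label{ann}
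\int_{S_\rho\cap\mathcal A}e=\pi d^2\log\frac{h_+}{h_-}+o(L).
\end{equation}

4. \emph{The cone over an annulus.} Let
\[
K=\{|x'|\le\gamma x_3,\ z_1\le x_3\le z_2\}\subset\mathcal A.
\]
By \eqref{up} we can choose $z_1\in[h_-,2h_-]$ and $z_2\in[h_+/4,h_+/2]$ so that $\int e\le CL$ on the two flat faces of $K$. Consider
\[
X=\Big(\frac{x'}{x_3},\frac{|x'|^2}{2x_3^2}\Big).
\]
The symmetric part of $\nabla X$ is diagonal, and $T_{11}+T_{22}=2W+|\partial_3u|^2$. Therefore in $K$
\[
\dv(TX)=\frac{2W+|\partial_3u|^2}{x_3}-\frac{|x'|^2}{x_3^3}\big(e-|\partial_3u|^2\big)\le(1+\gamma^2)\frac{2W+|\partial_3u|^2}{x_3}.
\]
Since $|X|\le2\gamma$, the flux of $TX$ through the flat faces is $O(\gamma L)$. On the lateral surface $X$ is orthogonal to $\nabla\theta$, and the exterior normal $\mathbf n$ satisfies $X\cdot\mathbf n\,d\cH^2=\gamma^2(1-\gamma^2/2)x_3\,d\theta\,dx_3$. By \eqref{model} the lateral flux is
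\[
\pi d^2(1-\gamma^2/2)\log(h_+/h_-)+o(L).
\]
In $K$ we have $|x|-\rho=(1+o(1))x_3$ and $\big||\partial_3u|^2-|\partial_\nu u|^2\big|\le CR^{-\eta/2}e$. Also $\int_Ke/x_3\le CL^2$ by \eqref{up}. The divergence theorem and \eqref{ann} now give
\begin{equation}\label{pay}
\int_{S_\rho\cap\mathcal A}e\le\int_K\frac{q}{|x|-\rho}\,dx+C\gamma L+o(L).
\end{equation}

5. The oscillation of $\zeta(\nu)$ on each shell tends to zero, so we can insert $\zeta$ on both sides of \eqref{pay}. The cones are disjoint and lie in $\{1<|x|-\rho<\rho/L\}$. Adding \eqref{core}, \eqref{rest} and the inequalities \eqref{pay}, we obtain \eqref{fib} with error
\[
C\alpha L+C_\alpha(\eta+\gamma)L+o(L).
\]
This is less than $\epsilon L$ if we choose first $\alpha$, and then $\eta$ and $\gamma$, small enough.
\end{proof}

We now average over the fibers. By Helly's theorem we can assume that
\[
y(\tau)=\lim_{k\to\infty}\frac{\Theta(R^\tau)}{\pi L}\le A
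\]
exists for all $\tau\in(0,1)$. By \eqref{mono} and \eqref{JT}, $J(R^\tau)/(\pi L)$ has the same limit wherever $y$ is continuous. We can also assume that the images of the measures
\[
\frac{e\,dx}{\pi L^2|x|}\qquad\text{and}\qquad\frac{q\,dx}{\pi L|x|}
\]
under $x\mapsto(\log|x|/L,\nu)$ converge weakly on $(0,1)\times\SF^2$ to measures $\fm$ and $\fq$. By \eqref{mono} and \eqref{JT}, their projections on $(0,1)$ are $y\,d\tau$ and $dy$.

\begin{proposition}\label{logmono}
We have $\fm\le\tau\fq$, and $y(\tau)/\tau$ is nondecreasing. If $y(\tau)/\tau$ is constant on an open interval $I$, then $\fm=\tau\fq$ on $I\times\SF^2$.
\end{proposition}
\begin{proof}
Let $0\le\varphi\in C_c(0,1)$. Multiply \eqref{fib} by $\varphi(\log\rho/L)/(\pi L^2\rho)$ and integrate over the regular radii. By \eqref{JT} and Lemma \ref{bad}, including the other radii changes the left hand side by at most $C/\Lambda+o(1)$. On the right we use Fubini's theorem and
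\[
\int_{\{\rho:\,1<|x|-\rho<\rho/L\}}\frac{\varphi(\log\rho/L)}{\rho\,(|x|-\rho)}\,d\rho\le\big(\varphi(\log|x|/L)+o(1)\big)\frac{\log|x|}{|x|}.
\]
Letting $k\to\infty$ and then $\Lambda\to\infty$ gives $\int\varphi\zeta\,d\fm\le\int\tau\varphi\zeta\,d\fq$, so $\fm\le\tau\fq$. Projecting on $(0,1)$ we get $y\,d\tau\le\tau\,dy$, that is, $d(y/\tau)\ge0$. If $y/\tau$ is constant on $I$, the nonnegative measure $\tau\fq-\fm$ has zero mass on $I\times\SF^2$.
\end{proof}

\section{The geometric structure of $u$}\label{Sgeo}

\subsection{The slow motion of the half lines}

In this subsection we assume $\mathbf H$ and that, for some real number $N$,
\begin{equation}\label{lin}
y(\tau)=N\tau\quad\text{on an open interval }I.
\end{equation}
Then $J(R^\tau)/(\pi L)\to N\tau$ locally uniformly on $I$. So Lemma \ref{lim} (iii) applies to every window $(0,\sigma_k)$ with $\log\sigma_k/L\to\tau\in I$. The limit is described by $\lambda=\sum m_i\delta_{b_i}$ and the degrees $d_i$, and $\sum m_i=N\tau$.

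Let $K$ be an open circular cone with vertex $0$ and exterior normal $\mathbf n$. Define $J_K$ and $Q_K$ like $J$ and $Q$, with $S_\sigma\cap K$ in place of $S_\sigma$. Set
\[
F_K(\sigma)=\int_{S_\sigma\cap K}T\nu,\qquad f_K(\sigma)=\sigma\int_{S_\sigma\cap\partial K}T\mathbf n,\qquad g_K(\sigma)=\sigma\int_{S_\sigma\cap\partial K}\nu\cdot T\mathbf n.
\]
The divergence theorem gives
\begin{equation}\label{ode}
\sigma F_K'=-f_K,\qquad\sigma J_K'=Q_K-g_K.
\end{equation}
A bar denotes the mean over $[\sigma,2\sigma]$ with respect to $d\sigma/\sigma$.

\begin{lemma}\label{flux}
Consider a limit in a window $(0,\sigma_k)$ as above, with no $b_i$ on $\partial K$. Then
\begin{equation}\label{FJ}
\frac{\bar F_K(\sigma_k)}{\pi L}\to\int_K\xi\,d\lambda(\xi),\qquad\frac{\bar J_K(\sigma_k)}{\pi L}\to\lambda(K).
\end{equation}
If $b_i$ is the only atom of $\lambda$ in $K$, then also
\begin{equation}\label{fg}
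g_K(\sigma_k)\to0,\qquad f_K(\sigma_k)\to-\pi\big(d_i^2b_i+\nabla_iH(b)\big).
\end{equation}
\end{lemma}
\begin{proof}
We have $T\nu=e\nu+O(\sqrt{qe})$, which gives \eqref{FJ}. The limits in \eqref{fg} are computed with $T^0(j_\infty)$, and the first is zero because $j_\infty\cdot\nu=0$. Outside $S$ the tensor $T^0(j_\infty)$ is divergence free and homogeneous of degree $-2$. So the second limit is unchanged if we replace $K$ by the cone with axis $b_i$ and a small half angle $\gamma$.

On its boundary circle in $\SF^2$ we have $\nabla\Psi=c\,\mathbf n+V$. Here $c=\frac{d_i}2\cot\frac\gamma2$, and $V$ is smooth near $b_i$ with $2d_iV(b_i)=-\nabla_iH$. By \eqref{jinf},
\[
T^0(j_\infty)\mathbf n=(\nabla\Psi\cdot\mathbf n)\nabla\Psi-\tfrac12|\nabla\Psi|^2\mathbf n=\tfrac12c^2\mathbf n+cV+O(1).
\]
The circle has length $2\pi\sin\gamma$, and the mean of $\mathbf n$ over it is $-b_i\sin\gamma$. Letting $\gamma\to0$ gives \eqref{fg}.
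\end{proof}

Fix $r_k$ with $\log r_k/L\to\tau_0\in I$, and a subsequence along which the window $(0,r_k)$ has a limit $(m_i,b_i,d_i)$. Assume $N>0$. Fix a small $\gamma$ such that the angles between the $b_i$ exceed $5\gamma$. Let $K_i'\subset K_i$ be the open cones with axis $b_i$ and half angles $\gamma$ and $2\gamma$. We write $F_i$ for $F_{K_i}$, and similarly for the other quantities.

\begin{lemma}\label{slow}
If $\log(\sigma_k/r_k)=o(L)$, then the window $(0,\sigma_k)$ has the same limit $(m_i,b_i,d_i)$.
\end{lemma}
\begin{proof}
We treat $\sigma_k\ge r_k$; the other case is symmetric. If $\sigma_k/r_k$ is bounded, the claim follows from homogeneity, so assume $\sigma_k/r_k\to\infty$. Let $\sigma_k^*$ be the first radius $\sigma\in[r_k,\sigma_k]$ with $Z\cap S_\sigma\not\subset\bigcup K_i'$, or $\sigma_k$ if there is none. Then $\sigma_k^*/r_k\to\infty$.

By Lemma \ref{far} (iii), $|f_i|+|g_i|\le C$ on $[r_k,\sigma_k^*/2]$. Also $J(\sigma_k)-J(r_k)=o(L)$. By \eqref{ode}, $\bar F_i$ and $\bar J_i$ change by $o(L)$ between $r_k$ and $\sigma_k^*/4$.

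Let $\lambda^*$ be a limit in the window $(0,\sigma_k^*)$. It is supported in the closure of $\bigcup K_i'$, and \eqref{FJ} gives
\[
\lambda^*(K_i)=m_i,\qquad\int_{K_i}(1-\xi\cdot b_i)\,d\lambda^*=0.
\]
Hence $\lambda^*=\sum m_i\delta_{b_i}$. It follows that $Z\cap S_{\sigma_k^*}\subset\bigcup K_i'$ for large $k$, so $\sigma_k^*=\sigma_k$. The degrees agree because $u$ does not vanish on $\partial K_i$ between the two radii.
\end{proof}

\begin{proposition}\label{quant}
Under \eqref{lin} we have $m_i=\tau_0d_i^2$ and $\sum d_i^2b_i=0$. In particular $N=\sum d_i^2$ is an even integer.
\end{proposition}
\begin{proof}
1. Let $\eta>0$. There is $\epsilon\in(0,\eta)$, with $\tau_0\pm2\epsilon\in I$, such that for large $k$ and $|\log(\sigma/r_k)|\le2\epsilon L$ we have $Z\cap S_\sigma\subset\bigcup K_i'$ and
\begin{equation}\label{unif}
|g_i(\sigma)|+|b_i\cdot f_i(\sigma)+\pi d_i^2|+\Big|\frac{\bar J_i(\sigma)}{\pi L}-m_i\Big|\le\eta.
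\end{equation}
Otherwise a diagonal sequence would contradict Lemmas \ref{flux} and \ref{slow}.

2. Set $M=J_i-b_i\cdot F_i$. By \eqref{FJ},
\[
\bar M(r_k)=o(L),\qquad\bar M(r_kR^{\pm\epsilon})\ge-o(L).
\]
By \eqref{ode} and \eqref{unif}, $|\sigma M'-Q_i+\pi d_i^2|\le\eta$. Let
\[
P_+=(\tau_0,\tau_0+\epsilon)\times(K_i\cap\SF^2),\qquad P_-=(\tau_0-\epsilon,\tau_0)\times(K_i\cap\SF^2).
\]
By Lemma \ref{far} (iii), $\fm$ vanishes near the lateral boundaries of $P_\pm$, and its projection on $(0,1)$ has no atoms. So the boundaries of $P_\pm$ are null for $\fm$ and for $\fq=\fm/\tau$. Integrating $M'$ upwards and downwards from $r_k$, we obtain
\[
\fq(P_+)\ge\epsilon(d_i^2-\eta),\qquad\fq(P_-)\le\epsilon(d_i^2+\eta).
\]

3. On the other hand, Proposition \ref{logmono} and \eqref{unif} give
\[
\fq(P_\pm)=\int_{P_\pm}\frac{d\fm}{\tau}=\epsilon\Big(\frac{m_i}{\tau_0}+O(\eta)\Big).
\]
Since $\eta$ is arbitrary, $m_i=\tau_0d_i^2$. From $\int_{S_\sigma}T\nu=0$ we get $\sum m_ib_i=0$, as in \eqref{FJ}. Finally $\sum d_i^2$ has the parity of $\sum d_i=0$.
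\end{proof}

\subsection{Monotonicity and quantization}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $A'\in(A,A+\epsilon)$ that is not an even integer. We claim that there is $r_0$ such that, for $R\ge r_0$,
\[
\cN(R)\le A'\quad\Rightarrow\quad\cN(\sqrt R)\le A'\ \text{ and }\ \cN\le A+\epsilon\text{ on }[\sqrt R,R].
\]
The theorem follows by applying this to $R,R^{1/2},R^{1/4},\dots$

If the claim is false, there is a sequence of counterexamples that satisfies $\mathbf H$ with constant $A'$. By Proposition \ref{logmono}, $y(\tau)\le A'\tau$ on $(0,1)$. Since $\Theta$ is monotone, this gives $\cN\le A'+o(1)$ uniformly on $[\sqrt R,R]$. So it is the first conclusion that fails, and $y(\frac12)\ge A'/2$. Then $y(\tau)=A'\tau$ on $(\frac12,1)$, and Proposition \ref{quant} says that $A'$ is an even integer. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Assume that $N=\liminf\cN(r)$ is finite. Theorem \ref{T3} gives $\limsup\cN(r)\le N$, so the limit exists. If $N=0$ the remaining statements hold with $p=0$. Otherwise, given $r_k\to\infty$, take $u_k=u$ and $R_k=r_k^2$. Then $\mathbf H$ holds and $y(\tau)=N\tau$ on $(0,1)$. Lemma \ref{lim} and Proposition \ref{quant} with $\tau_0=\frac12$ give \eqref{bd} and \eqref{rel}, and show that $N$ is even.
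\end{proof}

\subsection{The equilibrium of the half lines}

\begin{proof}[Proof of Theorem \ref{T4}]
1. By \eqref{rel}, $d_i^2\le N(u)/2$. So if $N(u)\le6$, all degrees are $\pm1$ and there are exactly $N(u)$ half lines.

The set of limit measures in \eqref{bd} is compact. Since they all have the same number of half lines, the angles between these exceed $5\gamma$ for a fixed $\gamma>0$. By Lemma \ref{lim} we can choose blow-downs $(b^l,d^l)$ that approximate the solution at radius $2^l$, with an error that tends to zero as $l\to\infty$. By homogeneity we can label them so that $b^{l+1}-b^l\to0$ and $d^l=d$ for large $l$.

2. Let $F_i^l=\bar F_K(2^l)$, where $K$ has axis $b_i^l$ and half angle $2\gamma$. Moving the axis to $b_i^{l+1}$ changes this by $o(1)$, by Lemma \ref{far} (iii). From \eqref{ode} and Lemma \ref{flux},
\[
F_i^l=\pi l\log2\,\big(d_i^2b_i^l+o(1)\big),\qquad F_i^{l+1}-F_i^l=\pi\log2\,\big(d_i^2b_i^l+\nabla_iH(b^l)+o(1)\big).
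\]
So $c_i^l=F_i^l/|F_i^l|=b_i^l+o(1)$ satisfies $c_i^{l+1}-c_i^l=l^{-1}\big(d_i^{-2}\nabla_iH(c^l)+o(1)\big)$. Therefore
\[
H(c^{l+1})-H(c^l)=\frac1l\Big(\sum_id_i^{-2}|\nabla_iH(c^l)|^2+o(1)\Big).
\]
We conclude by a standard argument for perturbed gradient schemes. For large $l$ the bounded sequence $H(c^l)$ cannot cross a given regular value of $H$ downwards. By Sard's theorem it converges. Suppose that a cluster point of $c^l$ is not critical. Then for some $\epsilon>0$ and infinitely many $l$, $H$ increases by a fixed amount between the indices $l$ and $\lfloor(1+\epsilon)l\rfloor$, which is impossible. Every blow-down is a cluster point of $c^l$, so it is critical.

3. Let $N(u)=4$, with $d_1=d_2=1$ and $d_3=d_4=-1$. Since $\sum b_i=0$, the vectors $v_i=b_1+b_i$, $i=2,3,4$, are mutually orthogonal and their sum is $2b_1$. At most one of them vanishes, because the $b_i$ are distinct. The equation $\nabla_1H=0$ says that, for some $t\in\R$,
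\[
\sum_{i=2}^4\frac{d_i\,v_i}{|b_1-b_i|^2}=t\,(v_2+v_3+v_4).
\]
If $v_2\ne0$, then $t>0$ and $v_3=v_4=0$, which is excluded. So $b_2=-b_1$, $b_4=-b_3$ and $|b_1-b_3|=|b_1-b_4|$. This means that $b_1\cdot b_3=0$.
\end{proof}

\subsection{Existence of $N$-junctions for every even $N$}

\begin{proof}[Proof of Theorem \ref{T2}]
1. Let $P(x)=\frac1m\operatorname{Re}(x_1+ix_2)^m$, whose zero set consists of $m$ vertical planes. Call $u=u_1+iu_2$ \emph{equivariant} if reflection in each of these planes changes $u$ into $-\bar u$, and reflection in $\{x_3=0\}$ changes $u$ into $\bar u$. On $\SF^2$ the map $\psi(\xi)=P(\xi)+i\xi_3$ has $2m$ zeros, and its differential at each of them is an isometry. Define the equivariant map
\[
u_{\rm test}(x)=\frac{|x|\,\psi(\nu)}{\max\{1,|x||\psi(\nu)|\}}.
\]
The part of $S_r$ where $r|\psi|\le1$ has bounded area and bounded energy. At angular distance $\gamma$ from the nearest zero, $|\nabla_{\SF^2}(\psi/|\psi|)|=1/\gamma+O(1)$. So the fiber $S_r$ has energy $2m\pi\log r+O(1)$ for $r\ge1$, and
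\[
E(u_{\rm test},B_R)\le2m\pi R\log R+CR.
\]

2. Let $u^R$ minimize $E(\cdot,B_R)$ among the equivariant maps equal to $u_{\rm test}$ on $S_R$. Projection on the unit disc does not increase the energy. Neither does replacing $u_1$ and $u_2$ by $|u_1|\operatorname{sgn}P$ and $|u_2|\operatorname{sgn}x_3$. So we can assume
\[
|u^R|\le1,\qquad Pu_1^R\ge0,\qquad x_3u_2^R\ge0.
\]
By symmetric criticality $u^R$ solves \eqref{GL}. Along a sequence $R\to\infty$ it converges in $C^2_{\rm loc}$ to an equivariant entire solution $U$ with the same sign properties. Theorem \ref{T3}, applied to $u^R$, gives $N(U)\le2m$.

3. By equivariance $U$ vanishes on the $2m$ half lines that form $\{P=0,\ x_3=0\}$. By Lemma \ref{lim} they belong to every blow-down, so $N(U)\ge2m$ by Theorem \ref{T1}.

If a component of $U$ vanished identically, $U$ would vanish on a plane. Its energy in $B_r$ would then be at least $cr^2$, which is not the case. By the strong maximum principle, $U_1\ne0$ where $P\ne0$, and $U_2\ne0$ where $x_3\ne0$. Hence $U$ has no other zeros.
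\end{proof}

\begin{thebibliography}{99}

\bibitem{BBO} F. Bethuel, H. Brezis, G. Orlandi, Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions, \emph{J. Funct. Anal.} 186 (2001), 432--520.

\bibitem{BOS1} F. Bethuel, G. Orlandi, D. Smets, Collisions and phase-vortex interactions in dissipative Ginzburg--Landau dynamics, \emph{Duke Math. J.} 130 (2005), 523--614.

\bibitem{BOS2} F. Bethuel, G. Orlandi, D. Smets, Quantization and motion law for Ginzburg--Landau vortices, \emph{Arch. Ration. Mech. Anal.} 183 (2007), 315--370.

\bibitem{BMR} H. Brezis, F. Merle, T. Rivi\`ere, Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$, \emph{Arch. Rational Mech. Anal.} 126 (1994), 35--58.

\bibitem{CWYY} H. Chen, J. Wei, H. Yan, W. Yang, Finite potential energy for entire solutions of the planar Ginzburg--Landau equation, arXiv:2607.17490.

\bibitem{DDMR} J. D\'avila, M. del Pino, M. Medina, R. Rodiac, Interacting helical vortex filaments in the three-dimensional Ginzburg--Landau equation, \emph{J. Eur. Math. Soc.} 24 (2022); arXiv:1901.02807.

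\bibitem{Fa} A. Farina, Finite-energy solutions, quantization effects and Liouville-type results for a variant of the Ginzburg--Landau systems in $\R^K$, \emph{Differential Integral Equations} 11 (1998), 875--893.

\bibitem{Fu} G. Fusco, Minimizing under relaxed symmetry constraints: Triple and $N$-junctions, arXiv preprint, June 2021.

\bibitem{LR1} F.-H. Lin, T. Rivi\`ere, Complex Ginzburg--Landau equations in high dimensions and codimension two area minimizing currents, \emph{J. Eur. Math. Soc.} 1 (1999), 237--311.

\bibitem{LR2} F.-H. Lin, T. Rivi\`ere, A quantization property for static Ginzburg--Landau vortices, \emph{Comm. Pure Appl. Math.} 54 (2001), 206--228.

\bibitem{LY} X. Lin, D. Yang, S. Yang, W. Yuan, Y. Zhang, A solution of Problem 2.5 by Brezis on the planar Ginzburg--Landau equation, arXiv:2609.19020.

\bibitem{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963), 189--206.

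\bibitem{PS} A. Pigati, D. Stern, Quantization and non-quantization of energy for higher-dimensional Ginzburg--Landau vortices, \emph{Ars Inveniendi Analytica} (2023), Paper No. 3; arXiv:2204.06491.

\bibitem{SS} E. Sandier, I. Shafrir, Small energy Ginzburg--Landau minimizers in $\R^3$, \emph{J. Funct. Anal.} 272 (2017); arXiv:1612.00821.

\end{thebibliography}
\end{document}
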